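\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Tower moves and the Gaussian free field\\ for the tilted twenty-vertex model}
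\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The twenty-vertex model is the ice model on the triangular lattice. With equal weights, its height function is a uniformly random graph homomorphism from the honeycomb lattice to $\Z$. This function is expected to fluctuate like a Gaussian free field at every non-frozen slope, and the prediction was recently confirmed at slope zero. We prove it at all non-frozen slopes, in the following form. Under the ergodic Gibbs measure of the given slope, and conditionally on the heights outside a large domain, the centered height function converges to a nondegenerate Gaussian free field with Dirichlet boundary conditions. The proof rests on a Bochner identity for the Markov chain of tower moves.
\end{abstract}

\section{Introduction}

The \emph{twenty-vertex model} is a model of ice on the triangular lattice. A configuration orients the edges so that three enter and three leave every vertex, which leaves $\binom63=20$ possibilities at a vertex. We give all twenty the same weight. Such an orientation is the gradient of a \emph{height function} $h$ on the dual honeycomb lattice, an integer-valued function that changes by exactly $1$ along each edge. The possible average slopes of $h$ fill a hexagon. The slopes in its interior are called \emph{non-frozen}, and each non-frozen slope $\rho$ belongs to exactly one ergodic Gibbs measure $\mu_\rho$ \cite{She}.

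The model goes back to Baxter, who computed its entropy \cite{Bax}. With domain wall boundary conditions it is related to domino tilings \cite{DG}, and it displays a liquid region bordered by frozen phases \cite{DDG}. The slope varies across the liquid region, so a description of this region calls for all the measures $\mu_\rho$. Rough random surfaces in two dimensions are expected to converge to the Gaussian free field (GFF); see \cite[Chapter 10]{She}.

When $\rho=0$, the model is equivalent to the loop $O(2)$ model at edge weight $1/\sqrt2$. Its fluctuations were shown to be logarithmic in \cite{DGPS}, and convergence to the GFF under zero boundary conditions is part of a recent theorem on Lipschitz functions \cite{OA1}. For the six-vertex model at slope zero, convergence to the GFF was proved in \cite{DKLM,ADHLM,OA2}.

Less is known at nonzero slope. Sheffield's theory shows that the tilted measures $\mu_\rho$ are rough, but gives no rate \cite{She}. To our knowledge, a GFF limit for tilted integer-valued surfaces with hard constraints has been obtained only for dimer models, which are determinantal \cite{Ken}, and for small perturbations of them \cite{GMT}. In this paper we obtain one for the twenty-vertex model at \emph{every} non-frozen slope. Sample $h$ from $\mu_\rho$, let $D$ be a smooth simply connected domain, and let $\F$ record the heights outside $\eps^{-1}D$. Theorem~\ref{thm:main} states that, as $\eps\to0$, the conditional law of $h-\E[h\mid\F]$ converges in probability to that of the GFF on $D$ with covariance
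\[
m\,(-\nabla\cdot K\nabla)^{-1}
\]
and Dirichlet boundary conditions. The number $m>0$ and the positive definite matrix $K$ depend only on $\rho$. The matrix is given by a variational formula, which we do not evaluate, and we do not determine the conditional mean $\E[h\mid\F]$.

Our strategy follows the one used for real-valued surfaces with convex interactions. There, the Helffer--Sj\"ostrand representation \cite{HS} turns covariances into an elliptic problem, and homogenization of this problem gives the GFF \cite{NS,GOS}. For integer heights, the derivative at a site has to be replaced by a discrete move. We use the \emph{tower moves} of Luby, Randall, and Sinclair \cite{LRS}, which raise a whole descending path at once. They were adapted to our lattice by Creed \cite{Cre} to prove rapid mixing. With suitable weights, the numbers of upward and downward tower moves agree up to a boundary term. We show that this balance yields a Bochner identity in which every term is nonnegative, and this identity supplies the elliptic problem.

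The ellipticity is degenerate, because no tower meets the inside of a frozen patch of the surface. Near the boundary of the hexagon of slopes, such patches can cover most of the lattice. The second ingredient is therefore geometric. Using Schr\"oder paths, we show that at each non-frozen slope the diameter of a frozen patch has moments of all orders, and that tower moves connect around every patch.

Section~\ref{sec:prelim} recalls the Gibbs measures and a concentration inequality. Section~\ref{sec:towers} introduces towers and proves the Bochner identity. In Section~\ref{sec:clusters} we study frozen patches and deduce an upper bound on variances. Section~\ref{sec:gff} contains the homogenization argument and the main theorem, and ends with a comparison to the case of slope zero.

\section{Preliminaries}\label{sec:prelim}

\subsection{Height functions and Gibbs measures}

The honeycomb lattice has vertices $\circ_z$ and $\bullet_z$ for $z\in\Z^2$, where $\bullet_z$ is adjacent to $\circ_z$, $\circ_{z+e_1}$, and $\circ_{z+e_2}$. When a vertex $x$ is used as a point of $\R^2$, it stands for its index $z$. We write $\dist$ for the graph distance.

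\begin{definition}
A \emph{height function} is an integer-valued function $h$ on the vertices that is even on the vertices $\circ_z$ and satisfies $|h(x)-h(y)|=1$ for adjacent $x,y$. We identify height functions that differ by a constant. For a finite set $\Lambda$, the \emph{$\Lambda$-fiber} of $h$ is the set of height functions that agree with $h$ outside $\Lambda$. We write $\F_\Lambda$ for the $\sigma$-field of events that are unions of $\Lambda$-fibers. A probability measure is \emph{Gibbs} if, for every finite $\Lambda$, its conditional law given $\F_\Lambda$ is uniform on the fiber.
\end{definition}

A translation-invariant measure has a \emph{slope} $\rho$, defined by $\E[h(\circ_z)-h(\circ_0)]=\rho\cdot z$. The slope is \emph{non-frozen} if $|\rho_1|$, $|\rho_2|$, and $|\rho_1-\rho_2|$ are all less than $2$. Equivalently, for some $c>0$,
\begin{equation}\label{eq:slope}
|\rho\cdot z|\le(1-c)\dist(\circ_0,\circ_z)\qquad\text{for all }z.
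\end{equation}

\begin{theorem}[{\cite[Chapters 6 and 9]{She}}]\label{thm:sheffield}
For each non-frozen $\rho$ there is exactly one translation-ergodic Gibbs measure $\mu_\rho$ of slope $\rho$.
\end{theorem}

To match the setting of \cite{She}, draw the honeycomb lattice as a brick wall in $\Z^2$ and put the redundant constraint $|h(x)-h(y)|\le3$ on the missing edges. Then $\lfloor h/2\rfloor$ is governed by a periodic Lipschitz simply attractive potential.

From now on $\rho$ is a fixed non-frozen slope, and $\E$ is the expectation under $\mu=\mu_\rho$. The constants $c,C>0$ may depend on $\rho$ and change from line to line. A family of random variables is \emph{tame} if, for every $p$, its $p$th moments are bounded.

\subsection{Concentration}

We use Daykin's inequality \cite{Day}: for subsets $\mathcal A,\mathcal A'$ of a finite distributive lattice,
\begin{equation}\label{eq:daykin}
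|\mathcal A|\,|\mathcal A'|\le|\mathcal A\wedge\mathcal A'|\,|\mathcal A\vee\mathcal A'|.
\end{equation}
In particular, if $\mathcal A\wedge\mathcal A'\subseteq\mathcal A$ and $\mathcal A\vee\mathcal A'\subseteq\mathcal A'$, then the uniform measure on $\mathcal A'$ stochastically dominates that on $\mathcal A$. The next lemma is the martingale argument of \cite{CEP}, carried out on a torus. A path is \emph{monotone} if $h$ is strictly monotone along it.

\begin{lemma}\label{lem:conc}
For all vertices $x\ne y$ and all $s>0$,
\begin{equation}\label{eq:conc}
\mu\Big(|h(y)-h(x)-\rho\cdot(y-x)|>s\sqrt{\dist(x,y)}\Big)\le Ce^{-cs^2}.
\end{equation}
The probability that a monotone path of length $r$ starts at $x$ is at most $Ce^{-cr}$.
\end{lemma}

\begin{proof}
Let $k_i=2\lfloor N\rho_i/2\rfloor$, and consider the uniform measure on height functions with $h(x+Ne_i)=h(x)+k_i$ for $i=1,2$. For large $N$ there is such a function, namely $x\mapsto\min_z\big(2\lceil k\cdot z/2N\rceil+\dist(x,\circ_z)\big)$. The measure is translation invariant with slope $k/N$.

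Fix $h(x)$ and reveal the heights along a geodesic from $x$ to $y$. At each step there are at most two outcomes. Let $\mathcal A^-$ and $\mathcal A^+$ be the sets of functions consistent with the lower and the higher one. By \eqref{eq:daykin}, the uniform measures on $\mathcal A^-$, $\mathcal A^+$, and $\mathcal A^-+2$ increase in this order. So the conditional mean of $h(y)$ changes by at most $2$ at each step, and Azuma's inequality applies. Any limit as $N\to\infty$ is a translation-invariant Gibbs measure satisfying \eqref{eq:conc}. Its ergodic components then have slope $\rho$, so it equals $\mu$ by Theorem~\ref{thm:sheffield}.

A monotone path of length $r$ from $x$ to $y$ forces $|h(y)-h(x)|=\dist(x,y)=r$. The last claim follows from \eqref{eq:slope}, \eqref{eq:conc}, and a union bound over $y$.
\end{proof}

In particular, we may assume that all monotone paths are finite.

\section{Towers and a Bochner identity}\label{sec:towers}

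\subsection{Tower moves}

\begin{definition}[Towers]
A vertex $x$ is \emph{raisable} if every vertex that can be reached from $x$ by a descending path, including $x$, has at most one lower neighbor. These vertices then form a path $T_x$ from $x$ to a local minimum, called the \emph{tower} of $x$. Exchanging lower and higher defines \emph{lowerable} vertices and their towers $T_x$. A vertex is \emph{free} if it is raisable or lowerable.

An edge $xy$ is a \emph{saddle} with top $x$ and bottom $y$ if $y$ is the only lower neighbor of $x$ and $x$ is the only higher neighbor of $y$. A hexagon is \emph{steep} if the heights of two opposite vertices, its \emph{top} and \emph{bottom}, differ by $3$.
\end{definition}

\begin{lemma}\label{lem:tri}
The two hexagons that contain a saddle are steep, and their tops are the two higher neighbors of the top of the saddle. Every vertex is exactly one of the following: raisable, lowerable, or an endpoint of a saddle.
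\end{lemma}

\begin{proof}
A hexagon containing the saddle $xy$ contains a descending path $x'xyy'$, which gives the first claim. For the second, we may assume by symmetry that $x$ has at most one lower neighbor. Then $x$ is neither lowerable nor the bottom of a saddle. If $x$ is not raisable, descend from $x$ to the first vertex with two lower neighbors. The last edge used is a saddle. It is also the first edge used, since otherwise the vertex before it would be the top of a steep hexagon and would have two lower neighbors. Conversely, the top of a saddle is not raisable.
\end{proof}

Let $T$ be the tower of a raisable vertex. Every edge that leaves $T$ goes up, so $h^T=h+2\cdot\mathbf 1_T$ is a height function. In $h^T$, the lowest vertex of $T$ is lowerable and its tower is $T$. We call $(h,T)$ an \emph{arrow} from $h$ to $h^T$. Thus the arrows leaving $h$ correspond to the raisable vertices, and the arrows entering $h$ to the lowerable ones. The \emph{weight} of an arrow is
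\[
w_T=3\quad\text{if }|T|=1,\qquad w_T=1\quad\text{otherwise.}
\]

Fix a finite set $\Lambda$, and for the rest of this section consider only arrows with $T\subseteq\Lambda$. These connect each fiber. Indeed, if $h<h'$ somewhere, then a vertex that minimizes $h$ on $\{h<h'\}$ is a local minimum of $h$ and can be raised. For a function $F$ of $h$ and functions $u,v$ on arrows, put
\[
dF(h,T)=\frac{F(h^T)-F(h)}{|T|},\qquad
\delta u(h)=\sum_{a\text{ enters }h}w_au(a)-\sum_{a\text{ leaves }h}w_au(a),
\]
\[
\langle u,v\rangle=\E\sum_Tw_T|T|\,u(h,T)\,v(h,T),\qquad\|u\|^2=\langle u,u\rangle.
\]
Since $\mu$ is uniform on fibers, $\langle dF,u\rangle=\E[F\,\delta u]$. Up to a constant factor, $-\delta d$ generates the tower chain of \cite{Cre}.

Let $\beta(h)$ be the total weight of the arrows leaving $h$ minus that of the arrows entering $h$, and set $\kappa(h,T)=\beta(h)-\beta(h^T)$. Let $B^+(h)$ be the set of $x\in\Lambda$ from which a descending path reaches the complement of $\Lambda$, with every vertex but the last having exactly one lower neighbor. Define $B^-(h)$ in the same way with ascending paths and higher neighbors.

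\begin{lemma}[Balance]\label{lem:balance}
If $e(T)$ is the number of edges from $T$ to the complement of $\Lambda$, then
\[
\kappa(h,T)=2e(T)+|B^+(h^T)\setminus B^+(h)|+|B^-(h)\setminus B^-(h^T)|\ \ge\ 0.
\]
\end{lemma}

\begin{proof}
The Laplacian $\sum_{y\sim x}(h(y)-h(x))$ equals $3,1,-1,-3$ when $x$ has $0,1,2,3$ lower neighbors. By Lemma~\ref{lem:tri}, a vertex of $\Lambda$ with one lower neighbor has its tower in $\Lambda$, or lies in $B^+(h)$, or is the top of a saddle contained in $\Lambda$, and these cases are exclusive. The same holds with lower and higher exchanged. Sum the Laplacian over $\Lambda$. The two ends of each saddle cancel and the sum telescopes, so
\[
\beta(h)=\sum_{x\in\Lambda,\ y\notin\Lambda,\ x\sim y}\big(h(y)-h(x)\big)-|B^+(h)|+|B^-(h)|.
\]
Raising $T$ decreases the first term by $2e(T)$. It can be done by raising one local minimum at a time. A local minimum in $\Lambda$ is neither equal nor adjacent to a vertex of $B^+(h)$. Hence $B^+(h)\subseteq B^+(h^T)$, and symmetrically $B^-(h^T)\subseteq B^-(h)$.
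\end{proof}

\begin{remark}
The inequality $\kappa\ge0$ is what makes path coupling work in \cite{LRS,Cre}. A telescoping comparison of outgoing and incoming long jumps is also used to prove stationarity for the growth process of \cite{Ton} and the crystal Markov chains of \cite{MV}.
\end{remark}

\subsection{The energy form}

We now expand $\E(\delta u)^2$ over pairs of arrows. Identities of this kind were used to bound spectral gaps in \cite{BCDP}. Let $T\ne T'$ be the towers of two arrows leaving $h$. If they are disjoint, then they are not adjacent, because the lower end of a connecting edge would lie in both. So the two moves commute. If they intersect, then $T\cap T'$ is a terminal segment of both. In that case $T\setminus T'$ is either empty or the tower of an arrow leaving $h^{T'}$, and it is then adjacent to $T'$.

\begin{definition}\label{def:forms}
To each $h$ we attach three families of quadratic forms in $u$.
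\begin{enumerate}
\item A \emph{square} is an ordered pair of arrows leaving $h$ with disjoint towers $T,T'$. Its form is
\[
w_Tw_{T'}\frac{|T|}{|T'|}\big(u(h^{T'},T)-u(h,T)\big)^2.
\]
\item A \emph{fork} is an unordered pair of arrows leaving $h$ with intersecting towers $T\neq T'$. Its \emph{size} is $n=|T\cup T'|$. Put $A=T\setminus T'$ and $A'=T'\setminus T$, and
\[
s=u(h,T)-u(h,T'),\quad p=u(h^{T'},A)-u(h,T'),\quad p'=u(h^T,A')-u(h,T),
\]
with $p=0$ if $A$ is empty and $p'=0$ if $A'$ is empty. With $\xi=(|A|p-|A'|p')/n$, the form is
\begin{equation}\label{eq:fork}
w_Tw_{T'}\Big(2n(s-\xi)^2-s^2+\frac{2n-2}{2n-1}\cdot\frac{|A|p^2+|A'|p'^2}{n}\Big).
\end{equation}
Exchanging lower and higher defines the forks entering $h$ and their forms.
\item A \emph{link} is an arrow $a$ entering $h$ and an arrow $b$ leaving $h$ whose towers $S,T$ are adjacent. Its \emph{size} is $n=|S|+|T|$. Each $p$ or $p'$ above is the difference of $u$ across a link. The form of the link is $\gamma\,(u(a)-u(b))^2$, where $\gamma$ is $w_aw_b$ minus the total coefficient of this square in the last terms of the forms \eqref{eq:fork}.
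\end{enumerate}
The \emph{energy} $\Q_\Lambda(u)$ is the expected sum of all these forms with towers in $\Lambda$, plus the \emph{boundary term} $\E\sum_Tw_T\,\kappa(h,T)\,u(h,T)^2$. We write $\Q_\Lambda(u,v)$ for the associated bilinear form.
\end{definition}

The forms of squares, forks, and links do not depend on $\Lambda$, and they vanish on constants.

\begin{prop}[Bochner identity]\label{prop:bochner}
Every form in Definition~\ref{def:forms} is nonnegative, and $\gamma\ge1/(2n)$ for a link of size $n$. For all $u$ and $F$,
\[
\E(\delta u)^2\le\Q_\Lambda(u)\qquad\text{and}\qquad\Q_\Lambda(dF,u)=\E[\delta dF\cdot\delta u].
\]
\end{prop}

\begin{proof}
Minimizing over $s$ gives $2n(s-\xi)^2-s^2\ge-\frac{2n}{2n-1}\xi^2$. Since $|A|+|A'|\le n-1$, the Cauchy--Schwarz inequality gives $\xi^2\le\frac{n-1}{n^2}(|A|p^2+|A'|p'^2)$. So \eqref{eq:fork} is nonnegative.

A link with towers $S,T$ occurs in at most one leaving fork. Indeed, such a fork is based at the tail of $a$, one of its towers is $S$, and the other has the same highest vertex as $T$. This fork has size $n$, and its weight is at most $w_aw_b$ because $w$ is nonincreasing in the length. It therefore contributes a coefficient of at most $w_aw_b\frac{2n-2}{2n-1}\frac{|T|}n$. Symmetrically, at most one entering fork contributes, with a coefficient of at most $w_aw_b\frac{2n-2}{2n-1}\frac{|S|}n$. Hence $\gamma\ge w_aw_b/(2n-1)$.

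Let $c_a=w_a$ for arrows entering $h$ and $c_a=-w_a$ for arrows leaving $h$. Then
\[
\delta u(h)^2=-\beta(h)\sum_ac_au(a)^2-\sum_{\{a,b\}}c_ac_b\big(u(a)-u(b)\big)^2.
\]
Sum this over a fiber. The first term gives the boundary term. A link gives $w_aw_b(u(a)-u(b))^2$, and a fork gives $-w_Tw_{T'}s^2$. All remaining pairs consist of commuting moves, and they come in groups of four. Consider the group generated by disjoint towers $T,T'$ leaving $h$, and put
\[
r=u(h^{T'},T)-u(h,T),\qquad r'=u(h^T,T')-u(h,T').
\]
Its four pairs add up to $2w_Tw_{T'}rr'$. Comparing with Definition~\ref{def:forms}, we find that $\Q_\Lambda(u)-\E(\delta u)^2$ is the expected sum of the terms
\[
\frac{w_Tw_{T'}}{|T||T'|}\big(|T|r-|T'|r'\big)^2\qquad\text{and}\qquad2n\,w_Tw_{T'}(s-\xi)^2
\]
over these groups and over all forks. If $u=dF$, computing $F(h^{T\cup T'})-F(h)$ along the two routes gives $|T|r=|T'|r'$ in the first case and $s=\xi$ in the second. Both claims follow.
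\end{proof}

\begin{example}
Let $\Lambda=\{x,y\}$ be an edge, with the other neighbors of $x$ at height $1$ and those of $y$ at height $2$. The fiber consists of $(h(x),h(y))=(0,1),(2,1),(2,3)$. There are three arrows, with towers $\{x\}$, $\{y\}$, $\{x,y\}$ and with $\kappa=4,4,8$. Let $u_1,u_2,u_3$ be the values of $u=dF$ on them, so that $u_3=(u_1+u_2)/2$. Then
\begin{align*}
\sum_h\delta u(h)^2&=(3u_1+u_3)^2+9(u_1-u_2)^2+(3u_2+u_3)^2\\
&=\tfrac{15}2(u_1-u_2)^2+12u_1^2+12u_2^2+8u_3^2.
\end{align*}
\end{example}

\begin{lemma}[Maximum principle]\label{lem:max}
If $\lambda>0$ and $\lambda F+\delta dF=G$ on a fiber, then $\lambda\max|dF|\le\max|dG|$.
\end{lemma}

\begin{proof}
Changing signs if necessary, let $M=\max dF=\max|dF|$. The value of $dF$ on any arrow is an average of its values on arrows with one-vertex towers. So $M$ is attained on an arrow $a=(h,\{x\})$. Let $h'$ be its head, and put $u=M-dF$. Then $u\ge0$ and $u(a)=0$, and $u=dF'$ for $F'=\frac M2\sum_\Lambda h-F$.

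If $(h,T)\ne a$ leaves $h$, then $(h',T\setminus\{x\})$ leaves $h'$, and this assignment is injective. Moreover,
\[
|T|\,u(h,T)=F'(h^T)-F'(h)\le F'(h^{T\cup\{x\}})-F'(h')=|T\setminus\{x\}|\,u(h',T\setminus\{x\}).
\]
So the weighted sum of $u$ over leaving arrows is at least as large at $h'$ as at $h$. Symmetrically, the sum over entering arrows is at least as large at $h$ as at $h'$. Thus $d\delta u(a)\le0$. Since $\delta M=-M\beta$, we get $d\delta dF(a)\ge M\kappa(a)\ge0$, and hence $\lambda M\le dG(a)$.
\end{proof}

\section{Frozen clusters and Schr\"oder paths}\label{sec:clusters}

A steep hexagon points in one of six directions, from its bottom to its top. A \emph{cluster} is a maximal set of steep hexagons of one direction that is connected through shared edges. Rotations of the lattice preserve the set of non-frozen slopes, so it suffices to study one direction.

Draw the lattice with $\bullet_z$ directly above $\circ_z$, and consider clusters that point upward. Let $H_z$ be the hexagon that runs from $\bullet_z$ up to $\tau_z=\circ_{z+e_1+e_2}$, and place its center at the \emph{lattice point} $(z_1-z_2,z_1+z_2)$. A \emph{Schr\"oder path} is a path through lattice points with steps $(1,1)$, $(1,-1)$, and $(2,0)$. We view it as a piecewise linear function $y(t)$. The maximum and the minimum of two such paths are again Schr\"oder paths.

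Let $h^*(\circ_z)=2(z_1+z_2)$ and $h^*(\bullet_z)=2(z_1+z_2)+1$. The function $\psi=(h^*-h)/2$ increases by $0$ or $1$ along each upward edge. Its level lines are Schr\"oder paths that may touch but do not cross or share a step. This is the usual path encoding of the model \cite{DG}, and every finite modification of the paths that respects these rules gives a height function. A hexagon is steep and points upward exactly when no path visits its center.

\subsection{The size of a cluster}

\begin{prop}\label{prop:tail}
Clusters are almost surely finite, and the diameter of the cluster containing a given hexagon is tame.
\end{prop}

\begin{proof}
Let $r$ be large. We show that $H_0$ lies in an upward cluster of diameter greater than $Cr$ with probability smaller than any power of $1/r$.

\emph{Step 1: two paths that do not touch.}
The cluster lies between two consecutive paths $y\le y'$. Outside an event of probability $Cr^8e^{-c\log^2r}$, none of the events in \eqref{eq:conc} with $s=\log r$ occurs within distance $r^2$ of the origin. The mean increments $1-\rho_i/2$ of $\psi$ in the directions $e_i$ are positive, so its mean level lines have a slope $\lambda$ with $|\lambda|<1$. Since $\psi$ is constant between $y$ and $y'$, we get, for integers $t,t'\in[-r,r]$,
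\begin{equation}\label{eq:regular}
|y'(t)-y'(t')-\lambda(t-t')|\le C\sqrt{|t-t'|}\,\log r,
\end{equation}
and $y'(t)-y(t)\le C\log^2r$. A cluster of diameter greater than $Cr$ must then reach abscissa $r$ or $-r$. The two cases are alike, and in the first we have
\begin{equation}\label{eq:gap}
0<y'-y\le C\log^2r\qquad\text{on }[0,r].
\end{equation}
Condition on the heights outside the box of radius $r^2$. Choose one of the $O(r^2)$ paths that meet the box to be $y$, and condition on all the others. We may assume that $|y'(0)|\le r$ and that \eqref{eq:regular} holds. It remains to bound the conditional probability of \eqref{eq:gap}.

\emph{Step 2: windows.}
Let $\ell=\lceil\log^5r\rceil$. By \eqref{eq:regular}, the increments of $y'$ over intervals of length $\ell$ vary by at most $C\sqrt\ell\log r$. So among any $C\log r$ consecutive multiples of $\ell$ there is a $t$ with
\begin{equation}\label{eq:flat}
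2y'(t)-y'(t-\ell)-y'(t+\ell)\le\sqrt\ell.
\end{equation}
Choose at least $r/\ell^2$ disjoint windows $[t-2\ell,t+2\ell]\subseteq[0,r]$ satisfying \eqref{eq:flat}, and condition on $y$ outside their interiors. The restrictions of $y$ to the windows are now independent. Each is uniform among the \emph{allowed} restrictions, those compatible with the two neighboring paths. Fix a window, and let $\mathcal E$ be the set of allowed restrictions that satisfy \eqref{eq:gap} on it. We will find at least $\ell^{-C}|\mathcal E|$ allowed restrictions that touch $y'$. The conditional probability of \eqref{eq:gap} is then at most $(1+\ell^{-C})^{-r/\ell^2}$, which suffices.

\emph{Step 3: coming within distance $2$.}
Take $y\in\mathcal E$, and let $P,P'$ be its first and last lattice points with abscissa in $[t-\ell,t+\ell]$. Let $\cB$ be the set of all Schr\"oder paths from $P$ to $P'$, and put $\cB_j=\{\pi\in\cB:\pi<y'+2j\}$.

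The number of Schr\"oder paths with displacement $(p+q,p-q)$ is the Delannoy number $\sum_i\frac{(p+q-i)!}{i!(p-i)!(q-i)!}$. By Stirling's formula, its logarithm is
\[
\Phi(p,q)+O(\log(p+q)),\qquad\Phi(p,q)=p\operatorname{arsinh}(q/p)+q\operatorname{arsinh}(p/q).
\]
The function $\Phi$ is smooth and homogeneous of degree one, and the chord $PP'$ has slope $\lambda+o(1)$. By Taylor's formula, each lattice point within distance $2\sqrt\ell$ of the midpoint of the chord therefore lies on a fraction at least $\ell^{-C}$ of the paths in $\cB$. By \eqref{eq:gap} and \eqref{eq:flat}, some such point lies above $y'$. Hence $|\cB_0|\le(1-\ell^{-C})|\cB|$.

Applying \eqref{eq:daykin} to $\cB_{j+1}$ and $\cB_{j-1}+2$ gives $|\cB_{j+1}||\cB_{j-1}|\le|\cB_j|^2$. Since $\cB_0\neq\emptyset$ and $\cB_{2\ell}=\cB$, it follows that
\[
\frac{|\cB_{-1}|}{|\cB_0|}\le\Big(\frac{|\cB_0|}{|\cB|}\Big)^{1/(2\ell)}\le1-\ell^{-C}.
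\]
Let $\mathcal G\subseteq\cB_0$ consist of the paths compatible with the path below $y$. This set is increasing in $\cB_0$, so \eqref{eq:daykin} gives $|\mathcal G\cap\cB_{-1}||\cB_0|\le|\cB_{-1}||\mathcal G|$. Thus $|\mathcal G\setminus\cB_{-1}|\ge\ell^{-C}|\mathcal G|$. Now sum over the possible parts of $y\in\mathcal E$ before $P$ and after $P'$. We obtain at least $\ell^{-C}|\mathcal E|$ allowed restrictions $y<y'$ with $y'(s)-y(s)\le2$ for some integer $s\in[t-\ell,t+\ell]$.

\emph{Step 4: touching.}
Take such $y$ and $s$. After moving $s$ by at most one, $(s,y'(s))$ is a lattice point and the gap is at most $3$. Now move $s$ downhill along $y'$ until $y'(s\pm1)\ge y'(s)$. This does not increase the gap, and by \eqref{eq:regular} it takes $O(\log^2r)$ steps. The Schr\"oder path $\Theta=y'(s)-|\cdot-s|$ lies below $y'$ and meets it only at $s$. By \eqref{eq:regular} and \eqref{eq:gap}, it lies below $y$ at the ends of the window. So $\max(y,\Theta)$ is an allowed restriction that touches $y'$. The difference $\max(y,\Theta)-y$ is unimodal and takes values in $\{0,1,2,3\}$ at the integers. Each new restriction therefore arises from at most $C\ell^6$ old ones. This gives the count required in Step 2.
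\end{proof}

\subsection{Going around a cluster}

By Lemma~\ref{lem:tri}, the two hexagons containing a saddle belong to one cluster, and they contain all neighbors of its endpoints. The third hexagon at the top $x$ of the saddle contains both higher neighbors of $x$. If it is steep, then $x$ is its bottom, so it belongs to the same cluster. The same holds at the bottom of the saddle. Thus every vertex that is not free lies on exactly one cluster.

\begin{definition}
Two free vertices are \emph{related} if they are adjacent, or are the two higher neighbors of the top of a saddle, or are the two lower neighbors of the bottom of a saddle.
\end{definition}

\begin{lemma}\label{lem:around}
Every finite cluster $\cC$ contains a free vertex. Any two free vertices of $\cC$ are joined by a chain of related free vertices of $\cC$.
\end{lemma}

\begin{proof}
Let $\cC$ point upward. If a vertex of $H\in\cC$ is lowerable, then so are the vertices on an ascending path from it to the top of $H$. Hence
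\begin{itemize}
\item[$(*)$] a lowerable vertex of $H\in\cC$ is joined to the top of $H$, which is then free.
\end{itemize}
The top $\tau_z$ of $H_z\in\cC$ has two lower neighbors. So either it is lowerable, or it is the bottom of a saddle and $H_{z+e_1},H_{z+e_2}\in\cC$. In the first case we call $\tau_z$ the \emph{exit} of $H_z$. In the second case, the exits of $H_z$ are those of $H_{z+e_1}$ and $H_{z+e_2}$.

Suppose that $H_{z+e_1},H_{z+e_2}\in\cC$. We claim that some exit of one is joined to some exit of the other. Their common edge is a saddle, so if both tops are free, they are related. If neither top is free, the exits of $H_{z+e_1+e_2}$ are exits of both. If exactly one top is free, it lies on $H_{z+e_1+e_2}\in\cC$. By $(*)$ it is joined to the top of that hexagon, which is an exit of the other one. This proves the claim. By downward induction on $z_1+z_2$, all exits of any one hexagon are joined.

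If $H_z,H_{z+e_i}\in\cC$, then either they share an exit, or $\tau_z$ is a lowerable vertex of $H_{z+e_i}$ and $(*)$ applies. Since $\cC$ is connected, all exits are joined. By $(*)$, so are all lowerable vertices of $\cC$, and symmetrically so are all raisable ones.

Finally, take a leftmost hexagon of $\cC$. The four vertices along its left side are free, since a saddle at any of them would give a hexagon of $\cC$ further left. They join its raisable bottom to its lowerable top.
\end{proof}

\subsection{A variance inequality}

Let $\Lambda$ be finite, and let $u=dF$ on the arrows in $\Lambda$. Extend $u$ by zero to all other arrows. For a free vertex $x$, let $U(x)=U(h,x)$ be the value of $u$ on the arrow at $h$ that corresponds to $x$.

\begin{lemma}\label{lem:related}
With a constant that does not depend on $\Lambda$,
\[
\E\sum_{x,y\text{ related}}\frac{(U(x)-U(y))^2}{(|T_x|+|T_y|)^{6}}\le C\,\Q_\Lambda(u).
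\]
\end{lemma}

\begin{proof}
Write $n=|T_x|+|T_y|$. We may assume that one of the two towers lies in $\Lambda$.

First let $x,y$ be adjacent, with $h(x)<h(y)$. If both are raisable, then $T_y=T_x\cup\{y\}$. When $y\in\Lambda$, the two arrows form a fork. The relation $s=\xi$ then bounds $|U(x)-U(y)|$ by the difference across a link of size at most $n$. When $y\notin\Lambda$, we have $U(y)=0$, and the arrow of $x$ has $\kappa\ge2$. The case of two lowerable vertices is symmetric.

In the remaining case, $x$ is raisable and $y$ is lowerable. If both towers lie in $\Lambda$, the arrows form a link. Suppose that only $T_y$ does. If $x\notin\Lambda$, then $e(T_y)\ge1$. If $x\in\Lambda$, then $x\in B^+(h)$, while $x$ has two lower neighbors once $T_y$ is lowered. Either way the arrow of $y$ has $\kappa\ge1$ by Lemma~\ref{lem:balance}. The case in which only $T_x$ lies in $\Lambda$ is symmetric. Each link and each boundary term has been used a bounded number of times, so Proposition~\ref{prop:bochner} gives
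\begin{equation}\label{eq:adjacent}
\E\sum_{x\sim y\text{ free}}\frac{(U(x)-U(y))^2}{|T_x|+|T_y|}\le C\,\Q_\Lambda(u).
\end{equation}

Now let $x,y$ be the higher neighbors of the top $o$ of a saddle; the lower neighbors of a bottom are treated symmetrically. Both are lowerable. If $T_x$ and $T_y$ intersect, they contain a path from $x$ to $y$, and we put $h'=h$. Otherwise, say $T_x\subseteq\Lambda$, and obtain $h'$ by lowering $T_x$. In $h'$, the vertices of $T_x$ are raisable, and $o$ and $y$ are lowerable. If $x'$ is the highest vertex of $T_x$, then $U(h',x')=U(h,x)$. The difference $U(h',y)-U(h,y)$ is either zero or the difference in a square with coefficient at least $1/n$. We join $x'$ to $y$ through $T_x$ and $o$.

In both cases the path has at most $n$ edges, and its vertices are free in $h'$ with towers of length at most $n$. Given $n$, $h'$, and one edge of the path, there are at most $Cn^2$ possible triples $(h,x,y)$. Since $h$ and $h'$ lie in the same fiber, the claim follows from \eqref{eq:adjacent}, the Cauchy--Schwarz inequality, and $\sum_nn^{-6}\cdot n^4<\infty$.
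\end{proof}

From now on $D\subset\R^2$ is a bounded simply connected domain with smooth boundary, $\Lambda=\Lambda_\eps=\{x:\eps x\in D\}$, and $\eps$ is small. Write $d_D$ for the Euclidean distance to $\partial D$. For a function $Z$ of $h$ and for $g\in C_c^\infty(D)$, put
\[
\widetilde Z=Z-\E[Z\mid\F_{\Lambda}],\qquad X_\eps(g)=\frac{\eps^2}2\sum_xg(\eps x)h(x).
\]
The variable $X_\eps(g)$ is defined up to a constant on each fiber, so $\widetilde X_\eps(g)$ is well defined. We have $dX_\eps(g)=\eps^2\bar g$, where $\bar g(T)$ is the average of $g(\eps x)$ over $x\in T$.

\begin{prop}\label{prop:var}
Let $x_T$ be the highest vertex of $T$. For $Z\in L^2(\mu)$,
\begin{equation}\label{eq:var}
(\E\widetilde Z^2)^{1/2}\le C_D\,|\Lambda|^{1/6}\Big(\E\sum_{T\subseteq\Lambda}\big(1+\eps^{-1}d_D(\eps x_T)\big)^3\,|T|^3\,|dZ(h,T)|^3\Big)^{1/3}.
\end{equation}
In particular,
\begin{equation}\label{eq:varX}
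\limsup_{\eps\to0}\big(\E\widetilde X_\eps(g)^2\big)^{1/2}\le C_D\,|D|^{1/6}\,\|d_D\,g\|_{L^3(D)}.
\end{equation}
The same constant $C_D$ works for all convex $D$.
\end{prop}

\begin{proof}
The fibers are connected, so we can solve $\delta dF=\widetilde Z$. Let $u=dF$. By Proposition~\ref{prop:bochner},
\begin{equation}\label{eq:three}
\Q_\Lambda(u)=\E\widetilde Z^2=\langle u,dZ\rangle.
\end{equation}
In each cluster choose a free vertex, outside $\Lambda$ if possible. Give its value of $U$ to all the non-free vertices of the cluster. Then $U$ vanishes outside $\Lambda$. Indeed, a non-free vertex outside $\Lambda$ starts a path to infinity that avoids $\Lambda$, and the first free vertex of this path lies on the same cluster.

By Lemma~\ref{lem:around}, the difference $\nabla_eU$ across an edge $e$ is a sum of differences between related vertices. Let $R_e\ge2$ bound the number of these vertices, their distance to $e$, and the lengths of their towers. By Proposition~\ref{prop:tail} and Lemma~\ref{lem:conc}, we can take the $R_e$ tame. For each vertex $x$, the sum of $R_e^{-3}$ over the edges with $\dist(e,x)\le R_e$ is bounded. So Lemma~\ref{lem:related} gives $\E\sum_eR_e^{-10}|\nabla_eU|^2\le C\Q_\Lambda(u)$. Only edges meeting $\Lambda$ contribute, and H\"older's inequality yields
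\[
\E\sum_e|\nabla_eU|^{3/2}\le C\,\Q_\Lambda(u)^{3/4}|\Lambda|^{1/4}.
\]
Interpolate $U$ linearly on each sublattice, and apply Hardy's inequality in a neighborhood of $\eps^{-1}D$ of bounded width. This gives
\[
\sum_{x\in\Lambda}\Big|\frac{U(x)}{1+\eps^{-1}d_D(\eps x)}\Big|^{3/2}\le C_D\sum_e|\nabla_eU|^{3/2},
\]
where the constant is universal for convex domains \cite{MMP}. Since $u(h,T)=U(x_T)$, applying H\"older's inequality to the last expression in \eqref{eq:three} gives \eqref{eq:var}. For \eqref{eq:varX}, use $|T||dX_\eps(g)|\le\eps^2\sum_{x\in T}|g(\eps x)|$ and Lemma~\ref{lem:conc}.
\end{proof}

\section{Gaussian fluctuations induced by tower moves}\label{sec:gff}

\subsection{The effective matrix}

We now consider arrows in the whole plane. Write each form of Definition~\ref{def:forms} as a sum of at most three squares of linear forms
\[
(\sD u)(c)=\sum_aq_{c,a}\,u(a),\qquad\sum_aq_{c,a}=0,
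\]
in a way that commutes with translations. We call the indices $c$ \emph{cells}. A cell involves at most four arrows, and $|q_{c,a}|\le Cn$ for a link or fork of size $n$. The \emph{anchor} $z_a\in\Z^2$ of an arrow is the position of the lowest vertex of its tower. We anchor each cell at one of its arrows. The two arrows in a cell coming from a square have the same tower and the same anchor. By Lemma~\ref{lem:conc}, the expected number of links and forks of size $n$ anchored at $0$ decays exponentially in $n$.

Let $\mathcal H$ and $\mathcal K$ be the Hilbert spaces of translation-invariant functions on arrows and on cells, with
\[
\|\chi\|_{\mathcal H}^2=\E\sum_{T\text{ anchored at }0}w_T|T|\,\chi(h,T)^2,\qquad
\|\Xi\|_{\mathcal K}^2=\E\sum_{c\text{ anchored at }0}\Xi(c)^2.
\]
The coordinates $z^1,z^2$ of the anchor are functions on arrows. The functions $\sD z^i$ are translation invariant and vanish on squares, so they belong to $\mathcal K$.

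\begin{definition}
A \emph{corrector} is a bounded $\chi\in\mathcal H$ with $\sD\chi\in\mathcal K$. Let $\Pi$ be the projection of $\mathcal K$ onto the orthogonal complement of all such $\sD\chi$. Define
\[
m=\|1\|_{\mathcal H}^2,\qquad K_{ij}=m^{-1}\langle\Pi\sD z^i,\Pi\sD z^j\rangle_{\mathcal K},\qquad\cL=-\nabla\cdot K\nabla.
\]
\end{definition}

Thus $m\,\theta\cdot K\theta=\inf_\chi\|\sD(\theta\cdot z+\chi)\|_{\mathcal K}^2$ for $\theta\in\R^2$. Lemma~\ref{lem:conc} gives $0<m<\infty$. For the moment we know only that $K$ is positive semidefinite.

\begin{lemma}\label{lem:const}
If $\chi\in\mathcal H$ and $\sD\chi=0$, then $\chi$ is constant.
\end{lemma}

\begin{proof}
The differences of $\chi$ across squares and links vanish. Then \eqref{eq:fork} reduces to a positive multiple of $s^2$, so $s=0$ for every fork. The chains in the proof of Lemma~\ref{lem:related}, with no restriction to $\Lambda$, show that related vertices carry the same value of $\chi$. By Lemma~\ref{lem:around}, all free vertices do. This common value is a translation-invariant function of $h$, and $\mu$ is ergodic.
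\end{proof}

Fix $f\in C_c^\infty(D)$ and put $g=f+\cL f$. On the fibers of a box $\Box_N\supseteq\Lambda_\eps$ of radius $N$, solve $\eps^2F+\delta dF=X_\eps(g)$, and let $v=v_{\eps,N}=dF$. By Proposition~\ref{prop:bochner} and Lemma~\ref{lem:max},
\begin{equation}\label{eq:resolvent}
\Q_{\Box_N}(v,\phi)+\eps^2\langle v,\phi\rangle=\eps^2\langle\bar g,\phi\rangle\quad\text{for all }\phi,\qquad|v|\le\|g\|_\infty.
\end{equation}
Taking $\phi=v$ shows that $\Q_{\Box_N}(v)$ and $\eps\|v\|$ are bounded.

\begin{prop}\label{prop:hom}
One can choose $N=N(\eps)$ so that $\eps\|v_{\eps,N}-\bar f\|\to0$ as $\eps\to0$.
\end{prop}

\begin{proof}
We use two-scale convergence in the mean \cite{BMW}, in the unfolded form of \cite{NV}.

Fix $\eps$. Along a subsequence of $N$, the functions $v_{\eps,N}$ converge weakly to a bounded function $v_\eps$, and the functions $\sD v_{\eps,N}$ on the cells in $\Box_N$ converge weakly to $\sD v_\eps$. Let $\phi$ be bounded, supported on arrows with anchors in a bounded set, and such that $\sD\phi$ is square integrable. We have $\kappa\le CN^2$. By Lemma~\ref{lem:balance}, $\kappa\phi$ vanishes on $(h,T)$ unless $h$ or $h^T$ has a monotone path of length $cN$ in $\Box_N$. So the boundary term in \eqref{eq:resolvent} tends to zero, and
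\begin{equation}\label{eq:weak}
\E\sum_c(\sD v_\eps)(c)\,(\sD\phi)(c)+\eps^2\langle v_\eps,\phi\rangle=\eps^2\langle\bar g,\phi\rangle.
\end{equation}

For $x\in\R^2$, let $\hat v_\eps(x)\in\mathcal H$ be the invariant function that agrees with $v_\eps$ on the arrows anchored at $\lfloor x/\eps\rfloor$. Define $\Xi_\eps(x)\in\mathcal K$ from $\eps^{-1}\sD v_\eps$ in the same way. Then
\[
\int\|\hat v_\eps\|_{\mathcal H}^2\,dx=\eps^2\|v_\eps\|^2\qquad\text{and}\qquad\int\|\Xi_\eps\|_{\mathcal K}^2\,dx=\E\sum_c(\sD v_\eps)(c)^2
\]
are bounded. Let $\hat v$ and $\Xi$ be weak limits along a sequence $\eps\to0$. For $\varphi\in C_c^\infty(\R^2)$ and a cell $c$ anchored at $0$, a change of variables gives
\begin{equation}\label{eq:parts}
\int\varphi\,\Xi_\eps(c)\,dx=\frac1\eps\,\sD\Big(\int\varphi\,\hat v_\eps\,dx\Big)(c)+\sum_aq_{c,a}\int\frac{\varphi(x-\eps z_a)-\varphi(x)}\eps\,\hat v_\eps(x)(a)\,dx.
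\end{equation}
The last term vanishes on squares and is at most $Cn^2$ on links and forks, so it is bounded in $\mathcal K$. Hence $\int\varphi\hat v_\eps$ is a corrector, and its image under $\sD$ tends to zero. By Lemma~\ref{lem:const}, $\hat v(x)$ is a constant $f_*(x)$ for almost every $x$.

Test \eqref{eq:weak} with $\phi(a)=\eps\varphi(\eps z_a)\chi(a)$, where $\chi$ is a corrector. In the limit we find that $\int\varphi\,\Xi$ is orthogonal to $\sD\chi$, so it is fixed by $\Pi$. Applying $\Pi$ to \eqref{eq:parts} and letting $\eps\to0$ now gives
\begin{equation}\label{eq:Xi}
\int\varphi\,\Xi\,dx=-\sum_i\Big(\int f_*\,\partial_i\varphi\,dx\Big)\,\Pi\sD z^i.
\end{equation}
Next, test \eqref{eq:weak} with $\phi(a)=\varphi(\eps z_a)$. Using \eqref{eq:Xi} for the derivatives of $\varphi$, we obtain $\int f_*(\varphi+\cL\varphi)=\int g\varphi$. Taking Fourier transforms shows that $f_*=f$. Then \eqref{eq:Xi} gives $\Xi=\sum_i\partial_if\,\Pi\sD z^i$, so $\int\|\Xi\|^2_{\mathcal K}=m\int f\cL f$. In particular, the limits do not depend on the sequence.

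Finally, take $\phi=v$ in \eqref{eq:resolvent}. By weak lower semicontinuity,
\[
\limsup_{\eps\to0}\,\limsup_N\,\eps^2\|v_{\eps,N}\|^2\le m\int gf-m\int f\cL f=m\int f^2,
\]
where $N$ runs through the chosen subsequence. Both $\eps^2\langle v_\eps,\bar f\rangle$ and $\eps^2\|\bar f\|^2$ tend to $m\int f^2$. Expanding $\eps^2\|v_{\eps,N}-\bar f\|^2$ completes the proof.
\end{proof}

\subsection{Convergence to the Gaussian free field}

The next statement is an approximate integration by parts for the height function.

\begin{prop}\label{prop:ibp}
For $f\in C_c^\infty(D)$ there are uniformly bounded functions $u_\eps$, supported on arrows in $\Lambda_\eps$, such that
\[
\eps\|u_\eps-\bar f\|\to0\qquad\text{and}\qquad\E\big(\widetilde X_\eps(\cL f)-\delta u_\eps\big)^2\to0.
\]
\end{prop}

\begin{proof}
Let $v=v_{\eps,N(\eps)}$ and $\Q=\Q_{\Box_{N(\eps)}}$. Since $v-\bar f$ is bounded, Proposition~\ref{prop:hom} and the Cauchy--Schwarz inequality give
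\begin{equation}\label{eq:weighted}
\eps^2\,\E\sum_{a:\ \eps z_a\in D}R_a\,|v(a)-\bar f(a)|\to0
\end{equation}
whenever the sums of the weights $R_a\ge0$ over each anchor are tame.

Choose $\zeta\in C_c^\infty(D)$ with $0\le\zeta\le1$ and with $\zeta=1$ near the support of $f$. For $a=(h,T)$ put $\zeta(a)=\zeta(\eps z_a)\mathbf 1_{T\subseteq\Lambda}$, and let $\eta=1-\zeta$. We take $u_\eps=\zeta v$, which has the first property. Towers and cells of size at least $c/\eps$ that meet $\Lambda$ contribute $o(1)$ to each sum below, by Lemma~\ref{lem:conc}.

We compare $\Q(\eta v)$ with $\Q(v,\eta^2v)$. Their boundary terms agree, and so do their terms from squares. For any other cell $c$, let $\eta_c$ be the value of $\eta$ on one of its arrows. Then $\sD(\eta v)(c)-\eta_c\sD v(c)$ and $\sD(\eta^2v)(c)-\eta_c^2\sD v(c)$ are both bounded in absolute value by
\[
r_c=2\sum_a|q_{c,a}|\,|\eta(a)-\eta_c|\,|v(a)|.
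\]
On a cell of size $n<c/\eps$ we have $|\eta(a)-\eta_c|\le C\eps n$, and $\bar f=0$ unless $\eta$ is constant on the cell. So $\E\sum_cr_c^2\to0$ by \eqref{eq:weighted}. As $\Q(v)$ is bounded, Proposition~\ref{prop:bochner} and \eqref{eq:resolvent} give
\[
\E(\delta v-\delta u_\eps)^2\le\Q(\eta v)=\Q(v,\eta^2v)+o(1)\le\eps^2\langle\bar g,\eta^2v\rangle+o(1)=o(1).
\]
Now let $Z=X_\eps(\cL f)-\delta v$. From $\eps^2v+d\delta v=\eps^2\bar g$ we get $dZ=\eps^2(v-\bar f)$. Then \eqref{eq:var} and \eqref{eq:weighted} show that $\E\widetilde Z^2\to0$. Since $\E[\delta u_\eps\mid\F_\Lambda]=0$, the second property follows.
\end{proof}

\begin{theorem}\label{thm:main}
For every non-frozen slope $\rho$, the matrix $K$ is positive definite. Let $D$ be a bounded simply connected domain with smooth boundary, and let $g\in C_c^\infty(D)$. Put $\sigma^2=m\int gf_0$, where $\cL f_0=g$ in $D$ and $f_0=0$ on $\partial D$. Then, as $\eps\to0$, we have $\E\widetilde X_\eps(g)^2\to\sigma^2$ and, for every $t\in\R$,
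\[
\E\big[e^{it\widetilde X_\eps(g)}\,\big|\,\F_{\Lambda_\eps}\big]\longrightarrow e^{-\sigma^2t^2/2}\qquad\text{in }L^1(\mu_\rho).
\]
\end{theorem}

\begin{proof}
For $f,g\in C_c^\infty(D)$, Proposition~\ref{prop:ibp} and \eqref{eq:varX} give
\begin{equation}\label{eq:cov}
\E\big[\widetilde X_\eps(g)\,\widetilde X_\eps(\cL f)\big]=\eps^2\langle\bar g,u_\eps\rangle+o(1)\longrightarrow m\int gf.
\end{equation}

Suppose that $K\theta=0$ for a unit vector $\theta$. Let $D$ be the unit disk contracted by a factor $b$ in the direction $\theta$, and let $f$ be a fixed nonzero test function contracted in the same way. Then $\int f^2=cb$ and $\int f\cL f\le Cb$. The right side of \eqref{eq:varX} for $g=f$ is at most $Cb^{3/2}$. So \eqref{eq:cov} and the Cauchy--Schwarz inequality give $cb\le Cb^{3/2}\,b^{1/2}$, which fails for small $b$. Hence $K$ is positive definite.

Return to a general $D$, and first let $g=\cL f$ with $f\in C_c^\infty(D)$. The variance converges by \eqref{eq:cov}. Write $X=\widetilde X_\eps(g)$, and let $Y$ be $\F_\Lambda$-measurable with $|Y|\le1$. Proposition~\ref{prop:ibp} gives
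\begin{align*}
\E[YXe^{itX}]&=\E\Big[Ye^{itX}\sum_Tw_T\,u_\eps(h,T)\big(e^{it\eps^2|T|\bar g(T)}-1\big)\Big]+o(1)\\
&=it\,\E\Big[Ye^{itX}\,\eps^2\sum_Tw_T|T|\,\bar f(T)\,\bar g(T)\Big]+o(1).
\end{align*}
By the ergodic theorem, $\eps^2\sum_Tw_T|T|\bar f\bar g$ converges in $L^1$ to $m\int fg=\sigma^2$. So $\Psi(t)=\E[Ye^{itX}]$ satisfies $\Psi'(t)=-\sigma^2t\,\Psi(t)+o(1)$, uniformly in $Y$ and locally uniformly in $t$. Therefore $\Psi(t)=e^{-\sigma^2t^2/2}\,\E Y+o(1)$ uniformly in $Y$, which is the claimed convergence in $L^1$.

For general $g$, the function $f_0$ is smooth up to the boundary. Let $f=\zeta_bf_0$, where $\zeta_b\in C_c^\infty(D)$ equals $1$ on $\{d_D\ge b\}$ and has $j$th derivatives of order $b^{-j}$. The function $d_D\cdot(\cL f-g)$ is bounded uniformly in $b$ and supported on $\{d_D\le b\}$. By \eqref{eq:varX}, $\limsup_\eps\E(\widetilde X_\eps(g)-\widetilde X_\eps(\cL f))^2$ tends to zero with $b$. Also $f\to f_0$ in $H^1(D)$, so $m\int f\cL f\to\sigma^2$. The theorem follows.
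\end{proof}

Since $X_\eps(g)$ is linear in $g$, the theorem gives joint convergence for any finite set of test functions. It also gives a rate for the roughness of $\mu_\rho$.

\begin{corollary}
For every non-frozen $\rho$ there is $c>0$ such that, for all large $r$,
\[
\max_{|z|\le r}\Var\big(h(\circ_z)-h(\circ_0)\big)\ge c\log r.
\]
\end{corollary}

\begin{proof}
The field $h(\circ_z)$ has ergodic stationary increments. So there is a measure $\nu$ on $[-\pi,\pi]^2\setminus\{0\}$ such that $\Var(\sum_za_zh(\circ_z))=\int|\hat a|^2\,d\nu$ for every finitely supported $a$ with sum zero. Take an odd $g\neq0$ supported in the unit disk, and put $a^\eps_z=\eps^2g(\eps z)$. By the ergodic theorem, $X_\eps(g)-\sum_za_z^\eps h(\circ_z)\to0$ in $L^2$. Since $\Var X_\eps(g)\ge\E\widetilde X_\eps(g)^2$, Theorem~\ref{thm:main} gives $\int|\hat a^\eps|^2d\nu\ge c$ for small $\eps$. Moreover $|\hat a^\eps(k)|\le C\min(|k|/\eps,\eps/|k|)$. Summing over dyadic $\eps\ge1/r$, we get
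\[
c\log r\le\int\min(1,r^2|k|^2)\,d\nu\le\frac Cr\sum_{j=1}^r\int\big(|e^{ijk_1}-1|^2+|e^{ijk_2}-1|^2\big)\,d\nu.
\]
The integrals on the right are sums of two of the variances in question.
\end{proof}

\subsection{Comparison with slope zero}

The restriction of $h/2$ to the vertices $\circ_z$ is a Lipschitz function on the triangular lattice. A vertex $\bullet_z$ has two possible heights if this function is constant on the surrounding triangle. Otherwise it has one, and the function changes along exactly two sides of the triangle. Each edge along which the function changes thus has weight $1/\sqrt2$, and the level lines form the loop $O(2)$ model. At slope zero these lines are closed loops with independent orientations, and the loops satisfy crossing estimates \cite{DGPS}. At nonzero slope there are infinite level lines, and this description is lost. The proof above uses neither the orientations nor the crossing estimates. The assumption that $\rho$ is non-frozen enters only through Theorem~\ref{thm:sheffield}, Lemma~\ref{lem:conc}, and Proposition~\ref{prop:tail}.

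The result of \cite{OA1} concerns zero boundary values, for which the mean height vanishes by symmetry. Theorem~\ref{thm:main} concerns boundary values sampled from $\mu_\rho$, and the conditional mean is then random. One expects it to be close to harmonic for $\cL$, but our argument does not control it.

\begin{question}
Let $g$ be an odd test function. Does the variance of $\E[X_\eps(g)\mid\F_{\Lambda_\eps}]$ tend to zero when first $\eps\to0$ and then $D$ increases to $\R^2$? Together with Theorem~\ref{thm:main}, a positive answer would give the central limit theorem for $X_\eps(g)$ in the full plane.
\end{question}

\end{document}
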